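\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Pwp}{\mathbb{P}_g^{\mathrm{WP}}}
\newcommand{\Ewp}{\mathbb{E}_g^{\mathrm{WP}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\dd}{\,\mathrm{d}}

\title[A short proof of the $2/9-\epsilon$ spectral gap]{A short proof that typical
hyperbolic surfaces have a spectral gap greater than $2/9-\epsilon$}
\author{Claude}
\date{Autonomous unpublished manuscript}

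\begin{document}

\begin{abstract}
We give a short proof of the theorem of Anantharaman and Monk that a Weil--Petersson random
hyperbolic surface of large genus has spectral gap at least $2/9-\epsilon$ with probability tending
to one. The same argument reaches the optimal value $1/4-\epsilon$. It uses an expansion in powers
of $1/g$ at one fixed order, whose higher coefficients are bounded by interpolation through much
smaller genera. No tangles are removed, and no estimate uniform in the order of expansion is needed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Pwp$ be the Weil--Petersson probability measure on the moduli space of closed hyperbolic
surfaces of genus $g$, and let $0=\lambda_0<\lambda_1\le\lambda_2\le\dots$ be the Laplace
eigenvalues of such a surface. By a theorem of Huber \cite{Huber}, $\lambda_1\le 1/4+o(1)$ as
$g\to\infty$. The purpose of this article is to give a short proof of the following lower bound, due
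to Anantharaman and Monk \cite{AM29}.

\begin{thm}\label{thm:29}
For every $\epsilon>0$,
\[
\lim_{g\to\infty}\Pwp\Big(\lambda_1\ge\frac29-\epsilon\Big)=1 .
\]
\end{thm}

The value $2/9$ plays no role in our argument. Theorem~\ref{thm:29} follows from the case
$\epsilon=1/36$ of the next statement, by Markov's inequality.

\begin{thm}\label{thm:main}
For every $0<\epsilon<1/4$ and $0<\delta<1$, as $g\to\infty$,
\[
\Ewp\Big[\#\Big\{j\ge1:\lambda_j\le\frac14-\epsilon\Big\}\Big]
=\cO_{\epsilon,\delta}\big(g^{\delta-1}\big).
\]
\end{thm}

The first uniform gap in this model is due to Mirzakhani \cite{Mir13}. Wu--Xue \cite{WX} and
Lipnowski--Wright \cite{LW} raised it to $3/16-\epsilon$, and there are two known ways to go further.
Anantharaman and Monk reach $2/9-\epsilon$ in \cite{AM1,AM29}, and $1/4-\epsilon$ in \cite{AM2}, by
exhibiting cancellations in the coefficients of an expansion in $1/g$. This requires the theory of
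Friedman--Ramanujan functions and the removal of tangled surfaces. Hide, Macera and Thomas \cite{HMT}
reach $1/4-\cO(g^{-c})$ by the polynomial method of Chen, Garza-Vargas, Tropp and van Handel
\cite{CGTV}, in the form developed by Magee, Puder and van Handel \cite{MPvH}. They do not analyse
the higher coefficients, but they need expansions to order $N$ with remainder $(cN)^{cN}g^{-N}$,
uniformly in $N$. These volume estimates are the hardest part of their proof, and are also used in
the extensions to surfaces with cusps \cite{Huang,HHMTWZ}.

Our observation is that both difficulties can be avoided. Let $P$ be a polynomial of degree $q$ which
approximates a step function on $[0,1]$, and consider
\[
u_g=\frac1g\,\Ewp\Big[\sum_{j\ge0}P(e^{-\lambda_j})\Big].
\]
On the spectral side, $u_g$ is bounded independently of $g$ and $q$. On the geometric side, crude
estimates show that $u_g$ is a polynomial in $1/g$ of degree $<N$, up to an error
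$\cO_N(e^{51q}g^{-N})$. The constant $51$ does not depend on $N$, so this approximation is already
meaningful in genus $G\approx e^{51q/N}$. Interpolating through the genera $G,2G,\dots,NG$ then
bounds the $k$-th coefficient by $\cO_N(G^k)$. If $q$ is a multiple of $\log g$ and $N$ is a large
constant, $G$ is a small power of $g$. Hence only the first two coefficients matter, and these are
explicit.

The closest earlier work is \cite{HMT}, whose general plan we follow. The idea of bounding the
coefficients of an expansion by means of an a priori spectral bound belongs to \cite{CGTV,MPvH}.
Test polynomials of logarithmic degree and interpolation over auxiliary genera also appear in
\cite{Huang}, where they are combined with the estimates of \cite{HMT}. The new point here is that a
\emph{fixed} order, with unspecified constants, is enough (Lemma~\ref{lem:extrap}). The price is that
we do not recover the rate $\epsilon=g^{-c}$ of \cite{HMT}, nor the bound of \cite{Huang,HHMTWZ} with
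$\delta=0$.

Apart from textbook material, we quote only Mirzakhani's integration formula, her volume recursion,
and the Mirzakhani--Zograf asymptotics of $V_{g,n}$. No earlier spectral gap result is used.
Section~\ref{s:vol} collects the facts we need about volumes, one of which is proved in
Appendix~\ref{s:app}. The expansion of the geometric side is obtained in Section~\ref{s:geo} and the
interpolation lemma in Section~\ref{s:extrap}. Section~\ref{s:proof} combines them.

\section{Weil--Petersson volumes and integration}\label{s:vol}

\begin{nota}
We write $\chi(S)$ for \emph{minus} the Euler characteristic of a surface $S$. The moduli space of
hyperbolic surfaces of genus $h$ with $n$ labelled geodesic boundary components of lengths
$\x=(x_1,\dots,x_n)$ is $\cM_{h,n}(\x)$. Its volume is $V_{h,n}(\x)$, with the orbifold convention
$V_{1,1}(x)=(x^2+4\pi^2)/48$. We put $V_{h,n}=V_{h,n}(0)$, $V_g=V_{g,0}$ and
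$|\x|=x_1+\dots+x_n$.
\end{nota}

\begin{nota}
A sequence $(v_g)$ in a normed space \emph{has an expansion} if, for every $N\ge1$, there are vectors
$b_0,\dots,b_{N-1}$ such that $\|v_g-\sum_{k<N}b_kg^{-k}\|=\cO_N(g^{-N})$ as $g\to\infty$. Its limit
is then $b_0$. This property is preserved by sums, by bounded linear maps, by shifts $g\mapsto g-a$,
and by multiplication by a scalar sequence which has an expansion.
\end{nota}

\subsection{Volume estimates}

Mirzakhani and Zograf \cite[Theorem 1.2]{MZ} proved that there is a constant $C>0$ such that, for each
fixed $n\ge0$,
\begin{equation}\label{eq:MZ}
\frac{\sqrt g\;V_{g,n}}{(2g-3+n)!\,(4\pi^2)^{2g-3+n}}
\quad\text{has an expansion, with limit }C .
\end{equation}

\begin{lem}\label{lem:ratio}
Let $w_m=(m-1)!\,(4\pi^2)^m/\sqrt m$.
\begin{enumerate}
\item If $a,n,n'\ge0$ are fixed and $m=2a+n-n'\ge0$, then
$(8\pi^2g)^m\,V_{g-a,n'}/V_{g,n}$ has an expansion, with limit $1$.
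\item We have $V_{h,n}\asymp_n w_{2h-2+n}$. Moreover, for fixed $n_1,n_2,K\ge1$,
\[
\sum_{h_1,h_2}V_{h_1,n_1}V_{h_2,n_2}=\cO_{n_1,n_2,K}\big(w_m\,m^{-K}\big),
\]
where the sum is over the $h_1,h_2$ for which the numbers $\chi_i=2h_i-2+n_i$ satisfy
$\chi_1,\chi_2\ge K$ and $\chi_1+\chi_2=m$.
\end{enumerate}
\end{lem}

\begin{proof}
Item (1) and the comparison with $w$ are immediate from \eqref{eq:MZ} and the positivity of volumes.
For the sum, note that
\[
\frac{w_{\chi_1}w_{\chi_2}}{w_m}\le\frac{\sqrt2}{m-1}\binom{m-2}{\chi_1-1}^{-1}.
\]
This is $\cO_K(m^{-K})$ for $\chi_1\in\{K,m-K\}$, and $\cO_K(m^{-K-1})$ for each of the fewer than $m$
values in between.
\end{proof}

Let $\cB_n$ be the space of continuous functions on $\R_{\ge0}^n$ for which the norm
$\sup_\x|f(\x)|e^{-|\x|}$ is finite. The next lemma is a weak form of results in \cite{Mir13,MZ,AM22}.
Its proof is short, and we give it in Appendix~\ref{s:app}.

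\begin{lem}\label{lem:boundary}
We have $V_{h,n}(\x)\le V_{h,n}\,e^{|\x|/2}$. For fixed $n\ge1$, the functions
$V_{g,n}(\cdot)/V_{g,n}$ have an expansion in $\cB_n$, with limit
$\prod_i\frac{\sinh(x_i/2)}{x_i/2}$.
\end{lem}

For fixed $h\ge0$ and $n\ge1$ with $2h-2+n\ge0$, put
\[
\rho_g^{h,n}(\x)=\frac{V_{g+1-h-n,\,n}(\x)}{V_g}.
\]
By Lemmas~\ref{lem:ratio}(1) and \ref{lem:boundary}, \emph{$\rho_g^{h,n}$ has an expansion in
$\cB_n$}. Its limit is $\prod_i\frac{\sinh(x_i/2)}{x_i/2}$ if $(h,n)=(0,2)$, and $0$ otherwise.

\subsection{The integration formula}

\begin{nota}
Let $X$ be a closed hyperbolic surface of genus $g\ge3$. A \emph{piece} of $X$ is a compact embedded
subsurface $Z$ with non-empty geodesic boundary, such that both $Z$ and $X\setminus Z$ are connected.
If $Z$ has signature $(h,n)$, its complement has signature $(g+1-h-n,n)$.
\end{nota}

Pieces of a given signature form a single mapping class group orbit. Mirzakhani's integration formula
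\cite[Theorem 7.1 and its proof]{Mir07} states that, for an isometry-invariant measurable function
$\Phi$ which is non-negative, or for which the integrals converge absolutely,
\begin{equation}\label{eq:int}
\Ewp\Bigg[\sum_{\substack{Z\text{ piece of}\\\text{signature }(h,n)}}\Phi(Z)\Bigg]
=\frac1{n!}\int_{\R_{>0}^n}\Big(\int_{\cM_{h,n}(\x)}\Phi\Big)\,
\rho_g^{h,n}(\x)\,x_1\cdots x_n\dd\x .
\end{equation}
Indeed, a pair $(X,Z)$ with $\partial Z$ labelled is described by $\x$, the two sides, and $n$ twists
in $\R/x_i\mathbb Z$, and the Weil--Petersson measure is the product measure in these coordinates.
Likewise, for the sum over oriented non-separating simple closed geodesics,
\begin{equation}\label{eq:nonsep}
\Ewp\Big[\sum_\gamma F(\ell(\gamma))\Big]
=\int_0^\infty F(\ell)\,\rho_g^{0,2}(\ell,\ell)\,\ell\dd\ell .
\end{equation}

\section{Expansion of the average over closed geodesics}\label{s:geo}

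\begin{nota}
Let $\cG(X)$ be the set of primitive oriented closed geodesics on $X$. Let $\cF$ be the space of
measurable functions $F:\R_{>0}\to\R$ with finite norm
$\|F\|=\sup_{\ell>0}\ell\,e^{6\ell}|F(\ell)|$. For $F\in\cF$, put
\[
\langle F\rangle_g=\Ewp\Big[\sum_{\gamma\in\cG(X)}F(\ell(\gamma))\Big].
\]
\end{nota}

This section proves the following statement. It is a crude version of \cite[Theorem 6.1]{AM1}, and
the leading term is that of Mirzakhani--Petri \cite{MP}. What matters to us is that the norm does not
depend on $N$.

\begin{prp}\label{prp:exp}
For every $N\ge1$ there are constants $C_N,g_N$ and bounded linear forms $b_0,\dots,b_{N-1}$ on $\cF$
such that, for all $F\in\cF$ and $g\ge g_N$,
\[
\Big|\langle F\rangle_g-\sum_{k<N}\frac{b_k(F)}{g^k}\Big|\le C_N\frac{\|F\|}{g^N}.
\]
Moreover, $b_0(F)=\int_0^\infty F(\ell)\,\frac{4\sinh^2(\ell/2)}{\ell}\dd\ell$.
\end{prp}

\subsection{Non-simple geodesics and the pieces they span}

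On a closed hyperbolic surface of genus $g$, primitive non-simple closed geodesics have length
$>2\operatorname{arcsinh}1>1$, and at most $(g-1)e^{L+6}$ of them have length $\le L$
\cite[\S4.2 and Lemma 6.6.4]{Buser}. Let $Y$ be a compact connected hyperbolic surface with geodesic
boundary, possibly empty. Doubling $Y$ if necessary, we get
\begin{equation}\label{eq:count}
\sum_{\gamma\in\cG(Y)\text{ non-simple}}e^{-2\ell(\gamma)}=\cO(\chi(Y)),
\end{equation}
with a universal constant. This is the only counting estimate we use.

In this subsection $\gamma$ is a primitive non-simple closed geodesic. Its image is a finite
connected graph. The components of $X\setminus\gamma$ are called its \emph{faces}.

\begin{nota}
Let $Z$ be a compact hyperbolic surface with geodesic boundary, containing $\gamma$ in its interior.
We say that $\gamma$ \emph{spans} $Z$ if, for every component $\beta$ of $\partial Z$, the component
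of $Z\setminus\gamma$ containing $\beta$ is an annulus $\beta\times[0,1)$.
\end{nota}

This condition is intrinsic to $Z$, and it puts no restriction on the other components of
$Z\setminus\gamma$. The far end of each annulus is a closed path in $\gamma$ homotopic to $\beta$, and
each edge of $\gamma$ has two sides. Therefore
\begin{equation}\label{eq:span}
\gamma\text{ spans }Z\quad\Longrightarrow\quad\ell(\partial Z)\le2\ell(\gamma).
\end{equation}

We shall sort geodesics by the piece left over when their largest face is removed (compare
\cite[Lemma 2.9]{HHMTWZ}). The complement of a piece is connected, so there will be no gluing patterns
to enumerate.

\begin{lem}\label{lem:face}
The pieces $Z$ of $X$ spanned by $\gamma$ are in bijection with the faces $U$ such that
$\chi(U)\ge1$. Here $U$ is the face containing $X\setminus Z$, and $\chi(Z)+\chi(U)=2g-2$. Two distinct
pieces $Z,Z'$ spanned by $\gamma$ satisfy $\chi(Z)+\chi(Z')\ge2g-2$.
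\end{lem}

\begin{proof}
If $\gamma$ spans a piece $Z$, then $X\setminus Z$ and the annuli along $\partial Z$ together form a
face $U$, and $\chi(U)=2g-2-\chi(Z)\ge 1$. This face determines $Z$, because $\partial Z$ consists of
the geodesics homotopic to the ends of $U$, and $Z$ is the side containing $\gamma$.

Conversely, let $U$ be a face with $\chi(U)\ge1$. Its metric completion $\overline U$ is a compact
hyperbolic surface whose boundary components are piecewise geodesic, each with at least one corner,
and with all angles $<\pi$. By convexity, the boundary components are homotopic in $\overline U$ to
disjoint simple closed geodesics, which cut off annuli and bound a connected subsurface $W$
\cite[\S1.6]{Buser}. These geodesics lie in $U$: one that touched the boundary would pass through a
corner, which is impossible at an angle $<\pi$. The closure $Z$ of $X\setminus W$ is the union of
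$\gamma$, these annuli and the other faces. It is therefore connected, and is a piece spanned by
$\gamma$.

Finally, the complements of two distinct spanned pieces lie in distinct faces, so they are disjoint.
Comparing areas gives the last claim.
\end{proof}

Given $K\ge1$, call a piece $Z$ \emph{$K$-thick} if it has at most $K+2$ boundary components and
$K\le\chi(Z)\le2g-2-K$. The next lemma uses the familiar device of growing a subsurface along a
geodesic, which serves the same purpose as \cite[Proposition 6.4]{AM1}.

\begin{lem}\label{lem:thick}
Suppose that $2g-2\ge K(K+3)$, and that $\gamma$ spans no piece with $\chi<K$. Then $X$ has a
$K$-thick piece $Z$ with $\ell(\partial Z)\le2\ell(\gamma)$.
\end{lem}

\begin{proof}
Build $\gamma$ one edge at a time, through connected graphs
$\Gamma_0\subset\dots\subset\Gamma_p=\gamma$, where $\Gamma_0$ is a vertex. Let $S_i$ be the union of a
regular neighbourhood of $\Gamma_i$ and of the discs in its complement. Then
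\[
\chi(S_i)=\#\{\text{edges of }\Gamma_i\}-\#\{\text{vertices of }\Gamma_i\}
-\#\{\text{disc components of }X\setminus\Gamma_i\}.
\]
Adding an edge does not decrease the last two numbers, so $\chi(S_{i+1})\le\chi(S_i)+1$. Also
$\chi(S_0)=-1$. Let $S$ be the first $S_i$ with $\chi(S_i)=K$, or $S=S_p$ if there is none. In both
cases $\chi(S)\le K$, so $S$ has at most $K+2$ boundary components.

The closure of $X\setminus S$ thus has at most $K+2$ components. None is a disc, and their values of
$\chi$ add up to at least $2g-2-K\ge K(K+2)$. Choose one, $W$, with $\chi(W)\ge K$, and let $Z_0$ be the
closure of $X\setminus W$. It is the union of $S$ and the other components, so it is connected and
$\chi(Z_0)\ge\chi(S)$. If $\chi(S)=K$, this gives $\chi(Z_0)\ge K$. Otherwise $S=S_p$, and $W$ is a
deformation retract of a face of $\gamma$. Then $\chi(Z_0)=2g-2-\chi(W)\ge K$ by
Lemma~\ref{lem:face} and the hypothesis.

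Since $W$ and $Z_0$ are connected and neither is a disc or an annulus, the curves of $\partial W$ are
essential and pairwise non-homotopic. Straightening them to geodesics turns $Z_0$ into a $K$-thick
piece $Z$. These curves are homotopic to closed paths in $\gamma$ which together use each edge at most
twice, so $\ell(\partial Z)\le2\ell(\gamma)$.
\end{proof}

\subsection{Proof of the expansion}

\begin{proof}[Proof of Proposition~\ref{prp:exp}]
Put $K=N+1$ and assume $2g-2\ge K(K+3)$. We split $\cG(X)$ into four families. All the bounds below
apply equally to $|F|$, which justifies the rearrangements. Expansions of linear forms are taken in
the dual space $\cF^*$.

\smallskip\noindent\emph{Simple non-separating geodesics.}
Their contribution is \eqref{eq:nonsep}. Since
$\int_0^\infty|F(\ell)|\,e^{2\ell}\,\ell\dd\ell\le\|F\|$, this linear form in $F$ is the image of
$\rho_g^{0,2}$ under a fixed bounded map $\cB_2\to\cF^*$. It therefore has an expansion, and its limit
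is the stated form $b_0$.

\smallskip\noindent\emph{Simple separating geodesics.}
Each of these is the boundary of the piece on its left. By \eqref{eq:int}, they contribute
\[
\sum_{h=1}^{g-1}\int_0^\infty F(\ell)\,\frac{V_{h,1}(\ell)\,V_{g-h,1}(\ell)}{V_g}\,\ell\dd\ell .
\]
By Lemmas~\ref{lem:ratio}(2) and \ref{lem:boundary}, the terms with $2h-1\ge K$ and $2(g-h)-1\ge K$ add
up to $\cO_K(\|F\|g^{-K})$. The other terms add up to
\[
2\sum_{1\le2h-1<K}\int_0^\infty F(\ell)\,V_{h,1}(\ell)\,\rho_g^{h,1}(\ell)\,\ell\dd\ell ,
\]
which, as in the previous case, has an expansion. Its limit is $0$.

\smallskip\noindent\emph{Non-simple geodesics spanning a piece with $\chi<K$.}
This piece is unique, by Lemma~\ref{lem:face}. The family therefore contributes
$\Ewp[\sum_{Z:\,\chi(Z)<K}\Phi_F(Z)]$, where
\[
\Phi_F(Z)=\sum_{\gamma\text{ spanning }Z}F(\ell(\gamma)).
\]
Such geodesics have length $>1$, so
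$|F(\ell(\gamma))|\le\|F\|\,e^{-2\ell(\gamma)}e^{-2\ell(\partial Z)}$ by \eqref{eq:span}. By
\eqref{eq:count} and Lemma~\ref{lem:boundary}, the function
$\Psi_F^{h,n}(\x)=\int_{\cM_{h,n}(\x)}\Phi_F$ is then $\cO_K(\|F\|e^{-3|\x|/2})$. It is linear in $F$ and
does not depend on $g$. By \eqref{eq:int}, the contribution equals
\[
\sum_{\substack{h\ge0,\ n\ge1\\1\le2h-2+n<K}}\frac1{n!}
\int_{\R_{>0}^n}\Psi_F^{h,n}(\x)\,\rho_g^{h,n}(\x)\,x_1\cdots x_n\dd\x .
\]
Each of these finitely many terms is the image of $\rho_g^{h,n}$ under a fixed bounded map
$\cB_n\to\cF^*$. So the sum has an expansion, with limit $0$.

\smallskip\noindent\emph{The remaining non-simple geodesics.}
By Lemma~\ref{lem:thick}, each of them satisfies
\[
e^{-4\ell(\gamma)}\le\Theta(X):=\sum_{Z\ K\text{-thick}}e^{-2\ell(\partial Z)} .
\]
By \eqref{eq:count}, the sum of $|F(\ell(\gamma))|$ over this family is $\cO(g\,\|F\|\,\Theta(X))$. Now
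\eqref{eq:int} and Lemmas~\ref{lem:boundary} and \ref{lem:ratio}(2) give
\[
\Ewp[\Theta]\le\sum_{n=1}^{K+2}\sum_h\frac{V_{h,n}V_{g+1-h-n,n}}{V_g}
\int_{\R_{>0}^n}e^{-|\x|}\,x_1\cdots x_n\dd\x=\cO_K(g^{-K}),
\]
where $h$ is restricted by $K\le2h-2+n\le2g-2-K$. This family thus contributes
$\cO_N(\|F\|g^{-N})$. Adding the four contributions proves the proposition.
\end{proof}

\section{Interpolation through smaller genera}\label{s:extrap}

The following elementary lemma replaces both the analysis of the coefficients in \cite{AM1,AM29} and
the uniform estimates of \cite{HMT}. It says that, for a bounded sequence, a large constant $M$ in the
remainder at order $N$ costs only $M^{2/N}$ at order $2$.

\begin{lem}\label{lem:extrap}
Let $N\ge2$ and $g_0\ge1$ be integers, and let $M\ge1$. Suppose that real numbers $u_g$ and
$a_0,\dots,a_{N-1}$ satisfy, for all integers $g\ge g_0$,
\[
|u_g|\le1\qquad\text{and}\qquad\Big|u_g-\sum_{k<N}\frac{a_k}{g^k}\Big|\le\frac M{g^N}.
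\]
Then, for all $g\ge g_0$,
\[
u_g=a_0+\frac{a_1}g+\cO_{N,g_0}\Big(\frac{M^{2/N}}{g^2}\Big).
\]
\end{lem}

\begin{proof}
Let $G=\lceil g_0M^{1/N}\rceil$, so that $G\ge g_0$ and $M\le G^N$. Put
$p(y)=\sum_{k<N}a_kG^{-k}y^k$. The hypotheses at $g=jG$ give $|p(1/j)|\le2$ for $j=1,\dots,N$. A
polynomial of degree $<N$ is determined linearly by its values at these $N$ fixed points. Hence
$a_k=\cO_N(G^k)$ for all $k<N$.

For $g\ge G$, we deduce that
\[
\Big|u_g-a_0-\frac{a_1}g\Big|\le\sum_{k=2}^{N-1}\frac{|a_k|}{g^k}+\frac{G^N}{g^N}
=\cO_N\Big(\frac{G^2}{g^2}\Big).
\]
For $g_0\le g<G$, each of $u_g$, $a_0$ and $a_1/g$ is $\cO_N(G^2/g^2)$. Since $G\le2g_0M^{1/N}$, the
lemma follows.
\end{proof}

\section{Proof of the main result}\label{s:proof}

\subsection{The trace formula}

Let $P(y)=\sum_{t=1}^qp_ty^t$ be a real polynomial without constant term. Put
\[
H(r)=P\big(e^{-1/4-r^2}\big),\qquad
\varphi(\ell)=\frac1{2\pi}\int_\R H(r)e^{-ir\ell}\dd r
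=\sum_{t=1}^qp_t\,\frac{e^{-t/4-\ell^2/(4t)}}{\sqrt{4\pi t}} .
\]
The Selberg trace formula \cite[\S9.5]{Buser} states that, on every closed hyperbolic surface $X$ of
genus $g$,
\[
\sum_{j\ge0}P(e^{-\lambda_j})=(g-1)I(P)+\sum_{\gamma\in\cG(X)}F_P(\ell(\gamma)),
\]
where
\[
I(P)=\int_\R H(r)\,r\tanh(\pi r)\dd r,\qquad
F_P(\ell)=\sum_{k\ge1}\frac{\ell\,\varphi(k\ell)}{2\sinh(k\ell/2)} .
\]
Taking expectations, we obtain
\begin{equation}\label{eq:T}
T_g(P):=\Ewp\Big[\sum_{j\ge0}P(e^{-\lambda_j})\Big]=(g-1)I(P)+\langle F_P\rangle_g .
\end{equation}

\begin{lem}\label{lem:FP}
We have $\|F_P\|\le e^{49q}\sum_t|p_t|$. If $|P(y)|\le\sigma\sqrt y$ on $[0,e^{-1/4}]$, then
\[
I(P)=\cO(\sigma)\qquad\text{and}\qquad b_0(F_P)=P(1)+\cO(\sigma),
\]
with universal constants.
\end{lem}

\begin{proof}
For $t\le q$ we have $\ell^2/(4t)\ge7\ell-49q$. Hence $|\varphi(\ell)|\le Ae^{-7\ell}$, where
$A=e^{49q}\sum_t|p_t|$. Since $\ell\le2\sinh(k\ell/2)$, it follows that
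\[
|F_P(\ell)|\le\frac A{e^{7\ell}-1}\le\frac{A}{\ell\,e^{6\ell}} .
\]

Under the second hypothesis, $|H(r)|\le\sigma e^{-r^2/2}$ on $\R$. So $I(P)$, $H(0)$ and
$\|\varphi\|_\infty$ are all $\cO(\sigma)$. Changing variables in each term of $F_P$ gives
\[
b_0(F_P)=\int_0^\infty\varphi(\ell)\sum_{k\ge1}\frac{2\sinh^2(\ell/2k)}{k\sinh(\ell/2)}\dd\ell .
\]
The term $k=1$ of the sum is $2\cosh(\ell/2)-2e^{-\ell/2}$, and the term $k=2$ is
$\frac12\tanh(\ell/4)$. For $k\ge3$, convexity gives $\sinh(\ell/2k)\le\frac3k\sinh(\ell/6)$, so these
terms add up to an integrable function. The whole sum is therefore
$2\cosh(\ell/2)+\frac12+\omega(\ell)$, for a fixed $\omega\in L^1(\R_{>0})$. Since
$H(r)=2\int_0^\infty\varphi(\ell)\cos(r\ell)\dd\ell$ for all complex $r$,
\[
b_0(F_P)=H(i/2)+\tfrac14H(0)+\int_0^\infty\varphi\,\omega=P(1)+\cO(\sigma).\qedhere
\]
\end{proof}

\subsection{The test polynomial}

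Fix $0<\epsilon<1/4$, and define $\theta\in(1/2,1)$ and $\eta>0$ by $\theta-\eta=e^{-1/4}$ and
$\theta+\eta=e^{-1/4+\epsilon}$. For $q\ge1$, consider the Bernstein polynomial
\[
P_q(y)=\sum_{\theta q\le k\le q}\binom qk\,y^k(1-y)^{q-k}.
\]
For $y\in[0,1]$, this is the probability that a binomial variable with parameters $(q,y)$ is at least
$\theta q$. In particular $P_q(0)=0$ and $P_q(1)=1$. Markov's inequality gives
\begin{equation}\label{eq:markov}
0\le P_q(y)\le y/\theta\le2y\qquad\text{on }[0,1],
\end{equation}
and Hoeffding's inequality \cite{Hoe} gives
\begin{equation}\label{eq:hoef}
P_q\le e^{-2\eta^2q}\ \text{ on }[0,e^{-1/4}],\qquad
P_q\ge1-e^{-2\eta^2q}\ \text{ on }[e^{-1/4+\epsilon},1].
\end{equation}
The geometric mean of the two upper bounds is $\sqrt{2y}\,e^{-\eta^2q}$. Moreover, the absolute values
of the coefficients of $P_q$ add up to at most $\sum_k\binom qk2^{q-k}=3^q$. Lemma~\ref{lem:FP} now
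yields
\begin{equation}\label{eq:Pq}
\|F_{P_q}\|\le e^{51q},\qquad I(P_q)=\cO(e^{-\eta^2q}),\qquad
b_0(F_{P_q})=1+\cO(e^{-\eta^2q}).
\end{equation}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix an integer $N\ge\max(3,\,204/(\delta\eta^2))$. For the moment, let $q\ge1$ be arbitrary and
independent of $g$.

By \eqref{eq:T} for the polynomial $P(y)=y$ and Proposition~\ref{prp:exp} at order $1$, the expected heat
trace $\Ewp[\sum_je^{-\lambda_j}]$ is $\cO(g)$. By \eqref{eq:markov}, there is thus a universal
constant $C_0\ge1$ such that, for all $q$ and all $g\ge g_1$,
\[
0\le\frac{T_g(P_q)}g\le C_0 .
\]
On the other hand, \eqref{eq:T}, \eqref{eq:Pq} and Proposition~\ref{prp:exp} at order $N-1$ give, for all
$q$ and all $g\ge g_{N-1}$,
\[
\frac{T_g(P_q)}g=I(P_q)+\frac{b_0(F_{P_q})-I(P_q)}g
+\sum_{k=2}^{N-1}\frac{b_{k-1}(F_{P_q})}{g^k}+\cO_N\Big(\frac{e^{51q}}{g^N}\Big).
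\]
We apply Lemma~\ref{lem:extrap} to $u_g=T_g(P_q)/(C_0g)$, with $M=\max(1,C_{N-1})\,e^{51q}$ and an
integer $g_0\ge\max(g_1,g_{N-1})$ depending only on $N$. After multiplying by $C_0g$ and using
\eqref{eq:Pq}, we obtain
\begin{equation}\label{eq:master}
T_g(P_q)=1+\cO_N\Big(g\,e^{-\eta^2q}+\frac{e^{102q/N}}g\Big)
\qquad\text{for all }q\ge1,\ g\ge g_0 .
\end{equation}

The constants in \eqref{eq:master} do not depend on $q$, so we may now take
$q=\lceil2\eta^{-2}\log g\rceil$. Then $e^{-\eta^2q}\le g^{-2}$, and $e^{102q/N}=\cO(g^\delta)$ by the
choice of $N$. The eigenvalue $\lambda_0=0$ contributes exactly $P_q(1)=1$ to $T_g(P_q)$. Hence
\[
\Ewp\Big[\sum_{j\ge1}P_q(e^{-\lambda_j})\Big]=\cO_{\epsilon,\delta}(g^{\delta-1}).
\]
Every term of this sum is non-negative. By \eqref{eq:hoef}, each $\lambda_j\le1/4-\epsilon$ contributes
at least $1-g^{-4}\ge1/2$. This proves Theorem~\ref{thm:main}, and with it Theorem~\ref{thm:29}.
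\end{proof}

\begin{rem}
Tangled surfaces are present in all the averages above. They have to be removed in \cite{AM29} because
the test function there is exponentially large at small eigenvalues, so that rare surfaces dominate
the expectation. Here each eigenvalue contributes at most $1$.
\end{rem}

\appendix

\section{Expansion of the volume polynomials}\label{s:app}

We prove Lemma~\ref{lem:boundary} by the finite-difference argument of \cite{Mir13,MZ,AM22}, without
keeping track of any constant. Write
\begin{equation}\label{eq:poly}
V_{g,n}(\x)=\sum_{d\in\N^n}[d]_{g,n}\prod_{i=1}^n\frac{(x_i/2)^{2d_i}}{(2d_i+1)!},
\end{equation}
where $\N=\{0,1,\dots\}$. The coefficients $[d]_{g,n}$ are non-negative, symmetric in $d$, and zero for
$|d|>3g-3+n$. We set them equal to zero if an entry of $d$ is negative, if $g<0$, or if $2g-2+n\le0$.

Mirzakhani's recursion \cite{Mir07}, in the form given in \cite[\S3.1]{Mir13}, reads as follows. For
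$2g-2+n\ge2$ and $d=(d_1,d')$,
\[
[d]_{g,n}=\sum_{L\ge0}\alpha_L\,R_{g,n}(d_1+L,d'),\qquad\alpha_L=(1-2^{1-2L})\zeta(2L),
\]
where
\begin{align*}
R_{g,n}(d)={}&8\sum_{j=2}^n(2d_j+1)\,\big[d_1+d_j-1,(d_i)_{i\ne1,j}\big]_{g,n-1}
+16\sum_{k_1+k_2=d_1-2}[k_1,k_2,d']_{g-1,n+1}\\
&+16\sum_{k_1+k_2=d_1-2}\ \sum_{\substack{h_1+h_2=g\\I\sqcup J=\{2,\dots,n\}}}
[k_1,d_I]_{h_1,|I|+1}\,[k_2,d_J]_{h_2,|J|+1}.
\end{align*}
We have $\alpha_0=1/2$ and $\alpha_L=\sum_{k\ge1}(-1)^{k-1}k^{-2L}$ for $L\ge1$. So, with
$\alpha_{-1}=0$, the differences $\alpha_L-\alpha_{L-1}$ are positive and $\cO(4^{-L})$.

\begin{proof}[Proof of Lemma~\ref{lem:boundary}]
The recursion gives
\begin{equation}\label{eq:diff}
[d_1,d']_{g,n}-[d_1+1,d']_{g,n}=\sum_{L\ge0}(\alpha_L-\alpha_{L-1})\,R_{g,n}(d_1+L,d')\ge0 .
\end{equation}
By symmetry, $v_{g,n}(d):=[d]_{g,n}/V_{g,n}$ lies in $[0,1]$. This also holds, by inspection, for the
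signatures $(0,3)$ and $(1,1)$. The first claim of the lemma follows from \eqref{eq:poly} and
$\sinh(s)/s\le e^s$.

Say that a sequence of functions $(f_g)$ on $\N^n$ is \emph{of order $N$} if, for some $D$ and all
large $g$, uniformly in $d$,
\[
f_g(d)=\sum_{k<N}\frac{c_k(d)}{g^k}+\cO\Big(\frac{(1+|d|)^D}{g^N}\Big),
\qquad c_k(d)=\cO\big((1+|d|)^D\big).
\]
We show by induction on $N$ that $(v_{g,n})_g$ is of order $N$ for every $n\ge1$. The case $N=0$ has
just been proved. Assume the statement for $N$. We claim that $gR_{g,n}/V_{g,n}$ is of order $N$.

In the first line of the definition of $R_{g,n}$, each bracket is a value of $v_{g,n-1}$ or
$v_{g-1,n+1}$ times the corresponding volume. The ratios $gV_{g,n-1}/V_{g,n}$ and
$gV_{g-1,n+1}/V_{g,n}$ have expansions by Lemma~\ref{lem:ratio}(1). The factors $2d_j+1$ and the sum
over $k_1,k_2$ only increase $D$.

In the second line, the values of $\chi$ for the two factors add up to $2g-3+n$. The terms where both
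values exceed $N$ contribute $\cO((1+|d|)g^{-N-1})$ to $gR_{g,n}/V_{g,n}$, by Lemma~\ref{lem:ratio}(2)
and the bound $v\le1$. There remain boundedly many choices of $(h_1,h_2,I,J)$. In each, one factor has
a fixed signature, so it is bounded and independent of $g$. The other is a value of $v_{g-a,n'}$ times
$V_{g-a,n'}$, with $a,n'$ fixed and $2a+n-n'\ge2$, and it is treated as in the first line. This proves
the claim.

Since $\alpha_L-\alpha_{L-1}$ decays exponentially, \eqref{eq:diff} shows that
$g\,(v_{g,n}(d_1,d')-v_{g,n}(d_1+1,d'))$ is of order $N$. By symmetry the same holds in each
coordinate. Summing $|d|$ such differences, starting from $v_{g,n}(0)=1$, we find that
$g\,(1-v_{g,n})$ is of order $N$. Hence $v_{g,n}$ is of order $N+1$, with $c_0=1$. This completes the
induction.

Finally, we insert these expansions in \eqref{eq:poly}. Since $(1+|d|)^D=\cO_D(4^{|d|})$ and
\[
\sum_{d\in\N^n}4^{|d|}\prod_i\frac{(x_i/2)^{2d_i}}{(2d_i+1)!}
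=\prod_i\frac{\sinh x_i}{x_i}\le e^{|\x|},
\]
we obtain an expansion of $V_{g,n}(\cdot)/V_{g,n}$ in $\cB_n$. As $c_0=1$, its limit is
$\prod_i\frac{\sinh(x_i/2)}{x_i/2}$.
\end{proof}

\end{document}
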